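\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\boldsymbol\delta}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Sharp dispersive estimates in higher dimensions]{Sharp dispersive estimates for higher dimensional Schr\"odinger operators with threshold eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

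\begin{abstract}
Let $H=-\Delta+V$ on $\R^n$, $n\ge5$, with $|V(x)|\les\la x\ra^{-\beta}$. For every $\beta>2$ and every type of zero energy eigenspace we find the optimal $L^1\to L^\infty$ decay rate of the low energy part of $e^{itH}P_{ac}$. If $\beta>\frac{n+1}2$, the evolution is an operator of rank at most $n+1$ plus an unweighted remainder $O(|t|^{-n/2})$. The finite rank term is absent exactly when $\int V\psi=\int x_jV\psi=0$ for all zero energy eigenfunctions $\psi$. The bound $|t|^{-n/2}$ can fail at $\beta=\frac{n+1}2$. We also remove the energy cut-off, in every dimension, for potentials with $\frac{n-3}2$ derivatives, which is the least number possible.
\end{abstract}

\maketitle

\section{Introduction}

We study the time decay of $e^{itH}$, where $H=-\Delta+V$ on $\R^n$, $V$ is real, and
$$\|V\|_{[\beta]}:=\sup_x\la x\ra^\beta|V(x)|<\infty\qquad\text{for some }\beta>2.$$
Here $\la x\ra=(1+|x|^2)^{1/2}$. Unless stated otherwise $n\ge5$, of either parity. The free evolution maps $L^1$ to $L^\infty$ with norm $(4\pi|t|)^{-n/2}$, and one asks when
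\begin{equation}\label{disp}
\|e^{itH}P_{ac}\|_{L^1\to L^\infty}\les|t|^{-n/2}.
\end{equation}
Three things can prevent this: an eigenvalue at zero, slow decay of $V$, and roughness of $V$. We determine the exact threshold for each.

When zero is not an eigenvalue, \eqref{disp} goes back to Journ\'e, Soffer and Sogge \cite{JSS}. Moulin and Vodev \cite{MV} proved its low energy part for $\beta>\frac{n+2}2$. Together with Vodev's work \cite{Vod}, this gives \eqref{disp} with a loss of $\frac{n-3}2$ derivatives, and they conjectured that $\beta>\frac{n+1}2$ suffices for that estimate. Goldberg and Visan \cite{GV} showed that \eqref{disp} can fail for compactly supported $V\in C^s$ if $s<\frac{n-3}2$. Sufficiency was proved for $s>\frac{n-3}2$, $n=4,5$, by Cardoso, Cuevas and Vodev \cite{CCV1}, and for $s=\frac{n-3}2$, $n=5,7$, by Erdo\u gan and Green \cite{EG}. For general $n$, \cite{CCV2} requires $\beta>n-1$ and $s>k_n$ for a certain $k_n<\frac n2$, and states the expectation that $k_n=\frac{n-3}2$ is enough.

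Jensen \cite{Jen} found, in weighted $L^2$ spaces, that an eigenvalue at zero slows the decay to $|t|^{2-n/2}$. The low energy $L^1\to L^\infty$ theory is due to Goldberg and Green \cite{GGeven,GGodd}, whose main theorem is our starting point. Let $P_e$ be the projection onto $\cN=\ker H$. They obtain the rate $|t|^{2-n/2}$ for $\beta>n$, the rate $|t|^{1-n/2}$ if $P_eV1=0$ and $\beta>n+4$, and the rate $|t|^{-n/2}$ if also $P_eVx=0$ and $\beta>n+8$. In the first two cases their remainder of order $|t|^{-n/2}$ acts between weighted spaces. The same moment conditions govern the $L^p$ theory of the wave operators \cite{GGwave,Yaj,EGL}. Most recently, Cheng, Miao and Yao \cite{CMY} showed for $\beta>n+4$ that the low energy wave operators are bounded on $L^\infty$ exactly when the harmonic second moments of $V\psi$ vanish as well.

To state our results, write $\la f,g\ra=\int fg$ and define
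$$X_2=L^1,\quad X_1=\Big\{f\in L^1:\int VP_ef=0\Big\},\quad X_0=\Big\{f\in X_1:\int xVP_ef=0\Big\}.$$
The integrals converge by Lemma~\ref{lem:eig}. Let $\kappa$ be the least $a$ with $X_a=L^1$, and let $d\le n+1$ be the codimension of $X_0$. Thus $\kappa=2,1,0$ are the three cases above, and $\kappa=0$ if $\cN=\{0\}$. Set
$$\gamma_\beta(t)=\begin{cases}\la t\ra^{-n/2},&\beta>\frac{n+1}2,\\ \la t\ra^{-n/2}\log(2+|t|),&\beta=\frac{n+1}2,\\ \la t\ra^{\frac12-\beta},&2<\beta<\frac{n+1}2,\end{cases}
\qquad \delta=\min\Big(\frac14,\frac{\beta-2}3\Big).$$
Fix any $\chi\in C_c^\infty(\R)$ equal to one near zero, and put $U(t)=e^{itH}\chi(H)P_{ac}$.

\begin{theorem}\label{thm:main}
Let $n\ge5$ and $\beta>2$. For $a,b\in\{0,1,2\}$, $f\in X_a$ and $g\in X_b$,
\begin{equation}\label{graded}
|\la U(t)f,g\ra|\les\big(\la t\ra^{\frac{a+b-n}2}+\gamma_\beta(t)\big)\|f\|_1\|g\|_1 .
\end{equation}
For large $|t|$ the following hold in the $L^1\to L^\infty$ norm.
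\begin{enumerate}
\item If $\kappa=2$, then
$$U(t)=\frac{4(4\pi)^{-\frac n2}}{(n-2)(n-4)}(-it)^{2-\frac n2}\,\Pi_2+O\big(|t|^{2-\frac n2-\frac\delta4}+\gamma_\beta(t)\big),$$
where $\la\Pi_2f,g\ra=\int VP_ef\int VP_eg$. If $\beta\ge\frac{n-1}2$, then $U(t)$ is within $O(|t|^{1-\frac n2})$ of a rank one operator.
\item If $\kappa=1$, then
$$U(t)=\frac{2(4\pi)^{-\frac n2}}{n(n-2)}(-it)^{1-\frac n2}\,\Pi_1+O\big(|t|^{1-\frac n2-\frac\delta4}+\gamma_\beta(t)\big),$$
where $\la\Pi_1f,g\ra=\int xVP_ef\cdot\int xVP_eg$.
\item If $\kappa=0$, then $U(t)=O(\gamma_\beta(t))$.
\item If $\beta>\frac{n+1}2$, there is an operator $F_t$ of rank $d$ with $U(t)=F_t+O(|t|^{-\frac n2})$. Every operator of smaller rank is at distance $\gtrsim|t|^{1-\frac n2}$ from $U(t)$.
\end{enumerate}
\end{theorem}

The term $\gamma_\beta$ cannot be improved, even for data orthogonal to $\cN$.

\begin{theorem}\label{thm:sharp}
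Let $2<\beta\le\frac{n+1}2$ and prescribe $\kappa\in\{0,1,2\}$. There are a real $V$ with $\|V\|_{[\beta]}<\infty$ and a zero eigenvalue of type $\kappa$, times $t_j\to\infty$, and unit vectors $f_j,g_j\in L^1$ with $P_ef_j=P_eg_j=0$, such that
$$|\la U(t_j)f_j,g_j\ra|\gtrsim\gamma_\beta(t_j).$$
There is also such an example with $\cN=\{0\}$ in which all derivatives of $V$ are $O(\la x\ra^{-\beta})$.
\end{theorem}

So, within $\beta>2$, the three rates of \cite{GGeven,GGodd} hold for all potentials precisely in the ranges
$$\beta\ge\tfrac{n-3}2\quad(\kappa=2),\qquad\beta\ge\tfrac{n-1}2\quad(\kappa=1),\qquad\beta>\tfrac{n+1}2\quad(\kappa=0).$$
These replace $\beta>n$, $\beta>n+4$ and $\beta>n+8$.

The same method controls high energies. Below, $C^s$ is the space of functions with bounded derivatives up to order $\lfloor s\rfloor$, the top ones being uniformly H\"older of order $s-\lfloor s\rfloor$ if $s$ is not an integer.

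\begin{theorem}\label{thm:high}
Let $n\ge4$, $\beta>\frac{n+1}2$ and $t\neq0$. Then
\begin{enumerate}
\item $\|e^{itH}\la H\ra^{-\frac{n-3}4}(1-\chi(H))P_{ac}\|_{L^1\to L^\infty}\les|t|^{-n/2}$;
\item if $\la x\ra^\beta V\in C^{\frac{n-3}2}$, then $\|e^{itH}(1-\chi(H))P_{ac}\|_{L^1\to L^\infty}\les|t|^{-n/2}$.
\end{enumerate}
\end{theorem}

Theorems~\ref{thm:main} and \ref{thm:high} combine to give the following.

\begin{corollary}\label{cor}
Let $n\ge5$, $\beta>\frac{n+1}2$ and $\la x\ra^\beta V\in C^{\frac{n-3}2}$. Then \eqref{disp} holds if and only if $\int V\psi=\int x_jV\psi=0$ for all $\psi\in\cN$ and all $j$. Parts (1)--(4) of Theorem~\ref{thm:main} hold with $e^{itH}P_{ac}$ in place of $U(t)$.
\end{corollary}

The smoothness exponent is optimal by \cite{GV}, and the decay exponent by Theorem~\ref{thm:sharp}. We also obtain the conjecture of Moulin and Vodev mentioned above; see Remark~\ref{rmk:four}. We do not treat $\beta\le2$, or the Kato-type class proposed in \cite[Remark 1]{MV}.

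As usual, the proofs start from Stone's formula. At each dyadic energy we eliminate the high momenta by a Schur complement. The eigenvalue then enters only as an amplification of the data, and what remains at low energy is a small effective potential. We add this potential one dyadic shell at a time. The waves scattered by a shell are estimated in $L^2$ in space and in a Wiener algebra in the spectral variable. The use of such algebras for dispersive estimates comes from three dimensions; see Beceanu and Goldberg \cite{BG}. At high energy we follow \cite{CCV2} in smoothing $V$ and reducing to finitely many Born terms, which we expand in Fourier modes of $V$ as in \cite{JSS}. The additional gain comes from the fact that a smooth potential deflects a fast wave only by a small angle.

Section~\ref{sec:res} contains the resolvent expansions and Section~\ref{sec:born} the main estimate on scattered waves. Theorems~\ref{thm:main}, \ref{thm:high} and \ref{thm:sharp} are proved in Sections~\ref{sec:low}, \ref{sec:high} and \ref{sec:sharp}, respectively. Section~\ref{sec:int} supplies the eigenfunction bounds and the integral estimates.

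\section{Resolvent expansions}\label{sec:res}

Throughout, $m=\frac{n-1}2$, $\lambda\in J=[\frac12,2]$, $h$ is a dyadic number and $\tau=h^2t$. We write $B_r$ for the ball of radius $r$ about the origin, $\dd_y$ for the point mass at $y$, $L^{p,s}=\la x\ra^{-s}L^p$ and $G_0=(-\Delta)^{-1}$. A bound holds \emph{with derivatives} if every $\partial_\lambda^k$ of the quantity obeys the same bound, with a constant depending on $k$.

We use three standard facts about $R_0^\pm(\lambda^2)=(-\Delta-\lambda^2\mp i0)^{-1}$. By the Hankel function asymptotics, the kernel satisfies
\begin{equation}\label{R1}
|e^{\mp i\lambda|z|}R_0^\pm(\lambda^2)(z)|\les|z|^{2-n}\one_{|z|<1}+\la z\ra^{-m}\quad\text{with derivatives.}
\end{equation}
The Agmon--H\"ormander estimate \cite{AH} gives
\begin{equation}\label{R2}
\|\one_{B_r}R_0^\pm(\lambda^2)\one_{B_L}\|_{L^2\to L^2}\les(rL)^{1/2},\qquad r,L\ge1.
\end{equation}
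Finally \cite{Ag,Kato}, the positive spectrum of $H$ is absolutely continuous. At every positive energy $1+VR_0^\pm$ is invertible on $L^{2,3/4}$, and the limiting resolvents of $H$ are $R_V^\pm=R_0^\pm(1+VR_0^\pm)^{-1}$, norm continuous in the energy as maps $L^{2,3/4}\to L^{2,-3/4}$.

For $\zeta\in C_c^\infty(\frac12,2)$ let $U_h(t)=e^{itH}\zeta(\sqrt H/h)$, taken to be zero on the non-positive spectrum. A dyadic partition of unity writes $U(t)$ and $e^{itH}(1-\chi(H))P_{ac}$ as sums of such operators, with $\zeta$ in a bounded subset of $C_c^\infty(\frac12,2)$. Each estimate below involves only finitely many derivatives of $\zeta$.

Fix a real radial $\Phi\in C_c^\infty(B_4)$ equal to one on $B_3$. With $E=h^2\lambda^2$, put
$$\Phi_h=\Phi(D/h),\qquad G=(1-\Phi_h^2)(-\Delta-E)^{-1},\qquad A=1+VG .$$
The symbol of $G$ is smooth and of order $-2$, so for any fixed $N$
$$|G(z)|\les g_h(z):=|z|^{2-n}\la hz\ra^{-N}\quad\text{with derivatives.}$$
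Write $f^h(z)=h^{-n}f(z/h)$. When $A$ is invertible on $L^1$, define
$$\cV=A^{-1}V,\qquad K(z,z')=h^{-n-2}(\Phi_h\cV\Phi_h)(z/h,z'/h),\qquad\sigma_f=\Phi(D)(A^{-1}f)^h .$$
The kernel $K$ is symmetric. For sources $\sigma,\sigma'$, which may depend on $\lambda$, and with $R_0^\pm=R_0^\pm(\lambda^2)$, set
\begin{align*}
F(\tau;\sigma,\sigma')&=\frac1{\pi i}\sum_\pm\pm\int e^{i\tau\lambda^2}\lambda\zeta(\lambda)\la R_0^\pm\sigma,\sigma'\ra\,d\lambda,\\
S_K(\tau;\sigma,\sigma')&=\frac1{\pi i}\sum_\pm\pm\int e^{i\tau\lambda^2}\lambda\zeta(\lambda)\la K(1+R_0^\pm K)^{-1}R_0^\pm\sigma,R_0^\pm\sigma'\ra\,d\lambda .
\end{align*}

\begin{lemma}\label{lem:schur}
If $A$ is invertible on $L^1$ for $\lambda\in J$, then $1+KR_0^\pm$ is invertible on $L^{2,3/4}$ and
\begin{equation}\label{stone}
\la U_h(t)f,g\ra=h^n\big[F(\tau;\sigma_f,\sigma_g)-S_K(\tau;\sigma_f,\sigma_g)\big].
\end{equation}
\end{lemma}

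\begin{proof}
The operator $VG$ is compact on each $L^{2,s}$ and gains $\beta$ powers of decay. Thus a null vector of $A$ in $L^{2,s}$ lies in $L^1$, and $A$ is invertible on $L^{2,s}$, consistently with its inverse on $L^1$. In the original variables $R_0=G+\Phi_hR_0\Phi_h$, so
$$1+VR_0=A(1+\cV\Phi_hR_0\Phi_h).$$
Hence the last factor is invertible on $L^{2,3/4}$, and so is $1+\Phi_h\cV\Phi_hR_0$. The transpose of $A^{-1}$ is $1-G\cV$, and multiplying out gives
$$R_V=GA^{-1}+(A^{-1})^t\,\Phi_hR_0(1+\Phi_h\cV\Phi_hR_0)^{-1}\Phi_h\,A^{-1}.$$
The first term is the same for both signs. Stone's formula and rescaling give \eqref{stone} for test functions. The bounds below extend it to $L^1$, and show that $f=\dd_y$, $g=\dd_x$ yields the continuous kernel of $U_h(t)$.
\end{proof}

It is enough to estimate $F$ and $S_K$ for the point sources $\Phi(D)\dd_y$. Indeed, if $\sigma=\Phi(D)\nu(\lambda)$, we absorb $\nu(\lambda,y)$ into $\zeta$ and integrate the bound against $\sum_{k\le N}\int_J|\partial_\lambda^k\nu(\lambda,y)|\,d\lambda$.

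We now invert $A$ for small $h$. For $f\in X_a$, $a\in\{1,2\}$, let $p_f$ be the Taylor term of degree $2-a$ of $\widehat{VP_ef}$ at zero. That is, $p_f=\int VP_ef$ if $a=2$, and $p_f(\xi)=-i\xi\cdot\int xVP_ef$ if $a=1$.

\begin{lemma}\label{lem:source}
There is $h_0>0$ such that for $h\le h_0$ the operator $A$ is invertible on $L^1$, and the following hold with derivatives.
\begin{enumerate}
\item $\|A^{-1}f\|_1\les\|f\|_{(h)}:=\|f\|_1+h^{-2}\|P_ef\|_2$.
\item If $f\in X_a$, then $\sigma_f=\Phi(D)(f^h+\nu_f)$ with $\|\la z\ra^\delta\nu_f\|_1\les h^{-a}\|f\|_1$.
\item If moreover $a\ge1$, then $\sigma_f=\sigma_f^0+\Phi(D)\nu'_f$, where
$$\widehat{\sigma^0_f}(\xi)=E^{-1}p_f(h\xi)\Phi(\xi),\qquad\|\nu_f'\|_1\les h^{\delta-a}\|f\|_1 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=\la x\ra^{-2-2\delta}$. It dominates $\la x\ra^\delta|V|$ and, by Lemma~\ref{lem:eig}, every $\psi\in\cN$. For $0\le s<2$ we have $g_h\les h^{-s}|z|^{2-n-s}$, so
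\begin{equation}\label{conv}
g_h*w\les h^{-s}\la x\ra^{-s-2\delta}.
\end{equation}
For $\psi\in\cN$, the equation $V\psi=\Delta\psi$ gives
$$e_\psi:=(1+GV)\psi=\Phi_h^2\psi-EG\psi,\qquad AV\psi=Ve_\psi,\qquad\la Ag,\psi\ra=\la g,e_\psi\ra .$$
For a second eigenfunction $\psi'$ it also gives
$$\la Ve_\psi,\psi'\ra-E\la\psi,\psi'\ra=\big\la[E^2G-(E-\Delta)\Phi_h^2]\psi,\psi'\big\ra .$$
The kernels of $\Phi_h^2-EG$ and of the operator in brackets are $O(h^2g_h)$ and $O(h^4g_h)$. If $\psi\in P_eX_a$, then $|\psi|\les\la x\ra^{a-n}$ by Lemma~\ref{lem:eig}. We apply \eqref{conv} with $s=0$ and with $s=a_\delta:=\max(a-\delta,0)$. For normalized $\psi,\psi'$ this gives, with derivatives,
\begin{equation}\label{epsi}
\begin{gathered}
\|e_\psi\|_\infty\les h^2,\qquad\|\la x\ra^\delta Ve_\psi\|_1\les h^{2-a_\delta},\\
|\la Ve_\psi,\psi'\ra-E\la\psi,\psi'\ra|\les h^{4-a_\delta}.
\end{gathered}
\end{equation}

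The map $y\mapsto VG_0\dd_y$ is continuous into $L^1$ and vanishes at infinity. Hence $VG_0$ is compact on $L^1$, and $A_0=1+VG_0$ is Fredholm of index zero. Its transpose has kernel $\cN$ in $L^\infty$, by Lemma~\ref{lem:eig}. Counting dimensions shows that $\ker A_0=V\cN$. Also $|(G-G_0)(z)|\les h^\delta|z|^{2-n+\delta}$, so $\|A-A_0\|_{L^1\to L^1}\les h^\delta$.

Write $g\in L^1$ as $V\psi+g'$, with $g'$ in a fixed complement of $V\cN$. Then $\|g'\|_1\les\|Ag\|_1+h^\delta\|g\|_1$. By \eqref{epsi} with $a=2$,
$$\la Ag,\bar\psi\ra=E\|\psi\|_2^2+O\big(h^{2+\delta}\|\psi\|_2^2+h^2\|g'\|_1\|\psi\|_2\big).$$
For small $h$ these two facts give $\|g\|_1\les\|Ag\|_{(h)}$, so $A$ is invertible. By \eqref{conv} and the first bound in \eqref{epsi}, $\|\partial_\lambda^kAg\|_{(h)}\les\|g\|_1$. Differentiating the inverse proves (1).

Let $f\in X_a$ with $\|f\|_1=1$. Put $\psi=P_ef$ and $f'=f-E^{-1}Ve_\psi$. By \eqref{epsi}, $\|f'\|_{(h)}\les h^{-a_\delta}$. Since $A^{-1}f=E^{-1}V\psi+A^{-1}f'$ and $A^{-1}=1-VGA^{-1}$, we have
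$$A^{-1}f=f+E^{-1}V\psi+\varrho,\qquad\varrho=-E^{-1}Ve_\psi-VGA^{-1}f',$$
and $\|\la x\ra^\delta\varrho\|_1\les h^{-a_\delta}$. Choose a Schwartz function $\phi$ with $\hat\phi\,\Phi=\Phi$, and set
$$\nu_f(z)=E^{-1}\int\phi(z-hx)V\psi(x)\,dx+\varrho^h(z).$$
The moments of $V\psi$ of order less than $2-a$ vanish, and $\int\la x\ra^{2-a+\delta}|V\psi|<\infty$. Subtract from $\phi(z-hx)$ its Taylor polynomial in $x$ of degree less than $2-a$. The remainder has $L^{1,\delta}_z$ norm $O(|hx|^{2-a}\la hx\ra^\delta)$, which proves (2). If the term of degree $2-a$ is subtracted too, the remainder has $L^1_z$ norm $O(|hx|^{2-a+\delta})$. That term produces $\sigma_f^0$, which proves (3).
\end{proof}

\begin{defin}
A smooth family of symmetric kernels $K(\lambda)$ has \emph{size} $(\eps,L_0)$, where $L_0\ge1$ is dyadic, if for each $k$ the kernel
$$\la z/L_0\ra^\beta\sup_{\lambda\in J}|\partial_\lambda^kK(\lambda)(z,z')|$$
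defines an operator of norm at most $C_k\eps$ on $L^2$. Multiplication operators are included in the obvious way.
\end{defin}

\begin{lemma}\label{lem:K}
\begin{enumerate}
\item For $h\le h_0$, $K$ has size $(h^\delta,1)$.
\item Let $h$ be large, and let $V$ be complex with $\|V\|_{[\beta]}\le h^{1/4}$. Then $\|A^{-1}-1\|_{L^1\to L^1}\les h^{-2}\|V\|_{[\beta]}$ with derivatives, and $K$ has size $(h^{-2}\|V\|_{[\beta]},h)$.
\item Let $h$ be fixed, and replace $\Phi$ by $\Phi(\cdot/\Lambda)$ with $\Lambda$ large in terms of $h$ and $\|V\|_{[\beta]}$. Then $A^{-1}$ is bounded on $L^{1,s}$ for $|s|\le2\beta$, with derivatives, and $K$ has size $(C,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry and Schur's test, it suffices to bound the $L^1\to L^1$ norm of $\Phi_h\cV\Phi_h$, with derivatives, with the weight placed on either side. Sobolev embedding in $\lambda$ takes care of the supremum, and rescaling contributes a factor $h^{-2}$.

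For (1) the weight is $\omega=\la hx\ra^\beta$, and $\omega|V|\les\la x\ra^{-\beta}+h^\beta$. The weight may be moved across the kernel of $\Phi_h$, which is $O(h^n\la hz\ra^{-N})$. It follows that
\begin{gather*}
\|\omega V\Phi_h\|_{L^1\to L^1}+\|V\Phi_h\omega\|_{L^1\to L^1}\les h^{2+\delta},\\
\|P_eV\Phi_h\omega\|_{L^1\to L^2}\les h^n,\qquad\|\omega VG\|_{L^1\to L^1}\les1 .
\end{gather*}
As $n-2\ge2+\delta$, Lemma~\ref{lem:source}(1) gives $\|\cV\Phi_h\omega\|_{L^1\to L^1}\les h^{2+\delta}$. The identity $\cV=V-VG\cV$ gives the same bound for $\omega\cV\Phi_h$.

In (2) and (3) the weight is $\la x\ra^\beta$. On $L^{1,s}$ the norm of $G$ is $O(h^{-2})$ and $O((\Lambda h)^{-2})$, respectively, so a Neumann series applies.
\end{proof}

\section{The Born series and scattered waves}\label{sec:born}

Besides point sources, we need sources whose momenta are close to a given line. Split $\xi=(\xi_\perp,\xi_\parallel)$ according to any direction. Fix an even $p\in C_c^\infty(|\xi_\perp|<2)$ equal to one for $|\xi_\perp|\le1$. Define
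$$\sigma_y^1=\Phi(D)\dd_y,\qquad\sigma_y^\vt=p(D_\perp/\vt)\Phi(D)\dd_y\quad(L_0^{-1}\le\vt\le\tfrac18),$$
and in both cases put
$$\varpi_L^\vt(y)=\min\Big(\vt,\frac L{L+|y|}\Big)^m .$$
This quantity is nondecreasing in $L$.

\begin{prop}\label{prop:born}
Let $K$ have size $(\eps,L_0)$. Assume that either
\begin{itemize}
\item[(a)] $\eps L_0^{7/4}$ is sufficiently small, or
\item[(b)] $1+KR_0^\pm$ is invertible on $L^{2,3/4}$ for $\lambda\in J$, and $L_0$ is large in terms of $K$. In this case the constants may depend on $K$.
\end{itemize}
Put $d_L=\eps(L/L_0)^{-\beta}$ and $M_L=L+|x|+|y|$. Then
\begin{equation}\label{main}
|S_K(\tau;\sigma_y^\vt,\sigma_x^{\vt'})|\les\la\tau\ra^{-\frac12}\sum_{L\ge L_0\ \mathrm{dyadic}}Ld_L\,\varpi^{\vt}_L(y)\,\varpi^{\vt'}_L(x)\min\Big(1,\frac{M_L}{\la\tau\ra}\Big)^n .
\end{equation}
\end{prop}

For $M\ge1$ and a function $\phi$ on $J$, let
$$\|\phi\|_{W(M)}=\inf\Big\{\int\Big(1+\frac{|\rho|}M\Big)^nd|\nu|(\rho):\ \phi(\lambda)=\int e^{i\lambda\rho}d\nu(\rho)\text{ on }J\Big\}.$$
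This is an algebra norm. It dominates the supremum and decreases with $M$, and $\|e^{i\lambda\rho}\|_{W(M)}\le2^n$ for $|\rho|\le M$. For $u=u(\lambda,z)$ and a given source point $y$, put
$$N_r(u)=\Big(\int_{B_r}\|u(\cdot,z)\|^2_{W(r+|y|)}\,dz\Big)^{1/2}.$$
The next two lemmas are proved in Section~\ref{sec:int}.

\begin{lemma}\label{lem:W}
For $M\ge1$,
\begin{gather}
\|\phi\|_{W(M)}\les M^{1/2}\sum_{k\le n+1}M^{-k}\|\phi^{(k)}\|_{L^2(J)},\label{embed}\\
\Big|\int e^{i\tau\lambda^2}\zeta(\lambda)\phi(\lambda)\,d\lambda\Big|\les\la\tau\ra^{-1/2}\min\Big(1,\frac M{\la\tau\ra}\Big)^n\|\phi\|_{W(M)} .\label{osc}
\end{gather}
\end{lemma}

\begin{lemma}\label{lem:free}
Let $u=R_0^\pm(\lambda^2)\sigma_y^\vt$ and $r\ge L_0$. Then
$$N_r(u)\les r^{1/2}\varpi_r^\vt(y),\qquad\|\partial_\lambda^k(e^{\mp i\lambda|y|}u)\|_{L^2(B_r)}\les r^{n+k}\varpi^\vt_r(y).$$
\end{lemma}

For a Banach space valued function on $J$, write $\phi=\cO_L(Q)$ if $\|\partial_\lambda^k\phi\|\le C_{k,\eta}QL^{k+\eta}$ for all $k\ge0$ and $\eta>0$. Such bounds multiply. If an operator family is $\cO_L(1)$ and has a uniformly bounded inverse, then the inverse is $\cO_L(1)$. Moreover, for any fixed $C$,
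\begin{equation}\label{LK}
\sup\|\phi\|\les Q\ \text{ and }\ \phi=\cO_L(QL^C)\quad\Longrightarrow\quad\phi=\cO_L(Q).
\end{equation}
This follows from $\|\phi^{(k)}\|_\infty\les\|\phi\|_\infty^{1-k/j}\|\phi\|_{C^j}^{k/j}$ with $j$ large.

\begin{proof}[Proof of Proposition~\ref{prop:born}]
The two signs are treated alike, and we take $R_0=R_0^+$. Let $K_L=\one_{B_L}K\one_{B_L}$ for $L\ge L_0$, $K_{L_0/2}=0$, and $D_L=K_L-K_{L/2}$. The kernel $D_L$ is supported in $B_L\times B_L$, and each $\sup_\lambda|\partial_\lambda^kD_L|$ has operator norm $O(d_L)$ on $L^2$.

\emph{Step 1: uniform invertibility.} Let $\|u\|_*=\sup_{r\ge L_0}r^{-1/2}\|u\|_{L^2(B_r)}$. By \eqref{R2},
\begin{equation}\label{RD}
\|R_0D_Lu\|_*\les Ld_L\|\one_{B_L}u\|_* .
\end{equation}
In case (a), it follows that the operators $(1+R_0K_L)^{-1}$ are uniformly bounded in this norm. In case (b), $1+R_0K$ is invertible on $L^{2,-3/4}$ by transposition. That space contains the $*$-space and is mapped into it by $R_0K$, so $1+R_0K$ is invertible on the $*$-space. Since $R_0K_L\to R_0K$ in norm, uniformly in $\lambda$, the same conclusion holds once $L_0$ is large.

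\emph{Step 2: the wave scattered by one shell.} Let $u=R_0\sigma^\vt_y$, $u_L=(1+R_0K_L)^{-1}u$ and $\varpi_L=\varpi_L^\vt(y)$. Then
$$u_L-u_{L/2}=-(1+R_0K_L)^{-1}R_0D_Lu_{L/2}=-R_0(K_Lu_L-K_{L/2}u_{L/2}).$$
For $L'\in\{L,L/2\}$ we have $\one_{B_L}u_{L'}=(1+\one_{B_L}R_0K_{L'})^{-1}\one_{B_L}u$. By Step 1 this inverse is uniformly bounded on $L^2(B_L)$ equipped with the $*$-norm. Lemma~\ref{lem:free} and the monotonicity of $\varpi_r$ give $\|\one_{B_L}u\|_*\les\varpi_L$. Hence, by \eqref{RD},
\begin{equation}\label{size}
\|u_L-u_{L/2}\|_*\les Ld_L\varpi_L .
\end{equation}

For derivatives we need only crude bounds. Note that $||z-z'|-|z||\le L$ for $z'\in B_L$. Use Schur's test for the first term in \eqref{R1} and the Hilbert--Schmidt norm for the second. This shows that $e^{-i\lambda|z|}R_0\one_{B_L}=\cO_L(L^C)$ as a map from $L^2$ to the $*$-space.

In particular $\one_{B_L}R_0K_{L'}=\cO_L(L^C)$. This family is bounded, so \eqref{LK} shows that it is $\cO_L(1)$. Therefore $(1+\one_{B_L}R_0K_{L'})^{-1}=\cO_L(1)$. By Lemma~\ref{lem:free},
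$$e^{-i\lambda|y|}K_{L'}u_{L'}=\cO_L(\eps L^C\varpi_L)\quad\text{in }L^2(B_L).$$
Since $\eps\le L^\beta d_L$, we may combine these bounds with \eqref{size} and \eqref{LK} to get
$$e^{-i\lambda(|z|+|y|)}(u_L-u_{L/2})=\cO_L(Ld_L\varpi_L)\quad\text{in the $*$-norm.}$$
Apply \eqref{embed} with $M=L$ at each $z$, take $\eta=\frac14$, and restore the phase. For $r\ge L$ we obtain
\begin{equation}\label{shell}
N_r(u_L-u_{L/2})\les r^{1/2}L^{7/4}d_L\varpi_L .
\end{equation}
As $\beta>2$, we have $\sum_LL^{7/4}d_L\les\eps L_0^{7/4}$. Summing \eqref{shell} gives
\begin{equation}\label{wave}
N_r(u_L)\les r^{1/2}\varpi_r,\qquad L\le r .
\end{equation}

\emph{Step 3: summation.} Define $v$ and $v_L$ in the same way from $\sigma_x^{\vt'}$. The resolvent identity and the symmetry of $K$ give the telescoping sum
\begin{equation}\label{tele}
\la K(1+R_0K)^{-1}u,v\ra=\sum_{L\ge L_0}\la D_Lu_{L/2},v_L\ra .
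\end{equation}
By the algebra property, \eqref{embed} for $D_L$ with $M=1$, and \eqref{wave} with $r=L$, the $L$-th term has $W(M_L)$ norm $\les Ld_L\varpi_L^\vt(y)\varpi_L^{\vt'}(x)$. Now apply \eqref{osc}.
\end{proof}

At least one of $L+|x|$ and $L+|y|$ is comparable to $M_L$. For point sources, the $L$-th term of the sum in \eqref{main} is therefore $\les Ld_L\min(1,L/\la\tau\ra)^m$. When $L_0$ is fixed this gives, uniformly in $x$ and $y$,
\begin{equation}\label{Sgamma}
|S_K(\tau;\sigma_y^1,\sigma_x^1)|\les\eps\la\tau\ra^{-1/2}\sum_LL^{1-\beta}\min\Big(1,\frac L{\la\tau\ra}\Big)^m\les\eps\gamma_\beta(\tau).
\end{equation}

\section{Dispersive estimates: the leading terms}\label{sec:low}

Put $\Theta(s)=\min(s,s^{-1})^\delta$. The free term is
\begin{equation}\label{F}
F(\tau;\sigma,\sigma')=(2\pi)^{-n}\int e^{i\tau|\xi|^2}\zeta(|\xi|)\,\hat\sigma(\xi)\hat\sigma'(-\xi)\,d\xi ,
\end{equation}
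with the sources evaluated at $\lambda=|\xi|$. For point sources it is $O(\la\tau\ra^{-n/2})$, and the phase is non-stationary unless $\la x-y\ra\approx\la\tau\ra$. Thus
\begin{equation}\label{Fbound}
|F(\tau;\sigma_y^1,\sigma_x^1)|\les\la\tau\ra^{-n/2}\,\Theta\big(\la x-y\ra/\la\tau\ra\big).
\end{equation}
For any single $h$, Lemma~\ref{lem:schur}, Lemma~\ref{lem:K}(3) and \eqref{Sgamma} now give
\begin{equation}\label{mid}
\|U_h(t)\|_{L^1\to L^\infty}\les_h\gamma_\beta(t).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{mid} we need only sum over $h\le h_0$. We take $h_0$ so small that case (a) of Proposition~\ref{prop:born} applies. Let $f\in X_a$ and $g\in X_b$ be unit vectors, and put $q=n-a-b>0$.

By Lemmas~\ref{lem:source} and \ref{lem:K} and by \eqref{Sgamma}, the $h$-th scattered term is $O(h^{q+\delta}\gamma_\beta(h^2t))$. We claim that
\begin{equation}\label{sumS}
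\sum_{h\le h_0}h^{q+\delta}\gamma_\beta(h^2t)\les\gamma_\beta(t)+\la t\ra^{-\frac q2-\frac\delta4}.
\end{equation}
Let $s=\min(n,2\beta-1)$. If $s<q+\delta$, use $\gamma_\beta(h^2t)\les h^{-s}\gamma_\beta(t)$. Otherwise use
$$\gamma_\beta(h^2t)\les\la h^2t\ra^{-q/2-\delta/4}\les h^{-q-\delta/2}\la t\ra^{-q/2-\delta/4}.$$
In both cases the resulting series is geometric, which proves the claim.

For the free terms, note that $\Theta(\la z-z'\ra/\la\tau\ra)\les\la z'\ra^\delta\Theta(\la z\ra/\la\tau\ra)$. By Lemma~\ref{lem:source}(2) and \eqref{Fbound},
$$h^n|F(\tau;\sigma_f,\sigma_g)|\les h^q\la h^2t\ra^{-n/2}\iint\Theta\Big(\frac{\la h(x-y)\ra}{\la h^2t\ra}\Big)\,d\mu_f(y)\,d\mu_g(x),$$
where $\mu_f=|f|\,dy+\dd_0$. The terms with $h^2|t|\le1$ sum to $O(\la t\ra^{-q/2})$. In the remaining range, the factor in front of the integral is at most $|t|^{-q/2}$. There the argument of $\Theta$ is comparable to $\la h(x-y)\ra/(h^2|t|)$, which at least halves when $h$ doubles. So the values of $\Theta$ have a bounded sum. This proves \eqref{graded}, and hence (3).

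Now let $a,b\ge1$. By Lemma~\ref{lem:source}(3), replacing $\sigma_f,\sigma_g$ by $\sigma_f^0,\sigma_g^0$ in $F$ produces an error that is covered by \eqref{sumS}. Summing \eqref{F} over $h$ gives
\begin{equation}\label{asym}
\begin{split}
\la U(t)f,g\ra&=(2\pi)^{-n}\int e^{it|\xi|^2}\chi_0(|\xi|)\frac{p_f(\xi)p_g(-\xi)}{|\xi|^4}\,d\xi\\
&\qquad+O\big(|t|^{-\frac q2-\frac\delta4}+\gamma_\beta(t)\big),
\end{split}
\end{equation}
where $\chi_0$ is a cut-off equal to one near zero. The integral vanishes by parity if $a\ne b$. For $j=1,2$ we have
$$(2\pi)^{-n}\int e^{it|\xi|^2}\chi_0(|\xi|)|\xi|^{-2j}d\xi=(4\pi)^{-\frac n2}\frac{\Gamma(\frac n2-j)}{\Gamma(\frac n2)}(-it)^{j-\frac n2}+O(|t|^{-N}).$$
The spherical mean of $\xi_i\xi_k$ is $\delta_{ik}|\xi|^2/n$. The expansions in (1) and (2) follow.

For (4), choose real $e_1,\dots,e_d$ spanning a complement of $X_0$. We arrange that those with label $a_i=1$ span a complement of $X_0$ in $X_1$. If $\kappa=2$, one further vector has label $a_i=2$. Let $\mathsf M_{ij}=\la U(t)e_i,e_j\ra$. By \eqref{asym}, the matrix $|t|^{(n-a_i-a_j)/2}\mathsf M_{ij}$ has a block diagonal limit as $t\to\pm\infty$. Its blocks are nonzero multiples of $(\int VP_ee_i)^2$ and of the Gram matrix of the independent vectors $\int xVP_ee_i$. So the limit is invertible, and $|(\mathsf M^{-1})_{ij}|\les|t|^{(n-a_i-a_j)/2}$ for large $|t|$. Define
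$$F_tf=\sum_{i,j}(\mathsf M^{-1})_{ij}\la U(t)f,e_j\ra\,U(t)e_i .$$
The symmetric form $\la(U(t)-F_t)f,g\ra$ vanishes if $f$ or $g$ is one of the $e_i$. On $X_0\times X_0$, both $U(t)$ and $F_t$ are $O(|t|^{-n/2})$ by \eqref{graded}. This proves the estimate. The least singular value of $\mathsf M$ is $\gtrsim|t|^{1-n/2}$, which gives the assertion about smaller rank.

Finally, let $\kappa=2$ and $\beta\ge\frac{n-1}2$, so that $\gamma_\beta(t)\les|t|^{1-n/2}$. Repeat the construction with $X_1$ in place of $X_0$ and a single vector $e\notin X_1$. Then $|\mathsf M|\approx|t|^{2-n/2}$. On $X_1\times X_1$ we have $F_t=O(|t|^{3-n}/|\mathsf M|)=O(|t|^{1-n/2})$, and $U(t)$ obeys the same bound. This completes (1).
\end{proof}

\section{Dispersive estimates: high energies}\label{sec:high}

In this section $n\ge4$, $\beta>m+1$ and $\alpha=m-1=\frac{n-3}2$. By \eqref{mid} we may assume that $h$ is large. Fix $x$, $y$ and $t$, and put
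$$\Theta_h=h^{-1}+\sum_{\ell\ge1\ \mathrm{dyadic}}\ell^{m+1-\beta}\,\Theta\Big(\frac{h(\ell+|x|+|y|)}{\la h^2t\ra}\Big).$$
Up to constants, the argument of $\Theta$ is a geometric progression in $h$ on each side of $h=|t|^{-1/2}$. Hence
\begin{equation}\label{Thsum}
\sum_{h\ge1}\Theta_h\les1\qquad\text{uniformly in }x,y,t.
\end{equation}

Let $\mathcal B$ be the ball of complex potentials with $\|V\|_{[\beta]}<c_0h^{1/4}$, where $c_0$ is small. For $V\in\mathcal B$, a kernel of size $(h^{-2}\|V\|_{[\beta]},h)$ falls under case (a) of Proposition~\ref{prop:born}. Apply \eqref{main} to such a kernel at the points $hx,hy$, with $\vt'\approx\vt$ and $L=h\ell$. We have
$$\varpi^\vt_L\varpi^{\vt'}_L\les\vt^m\min(\vt,L/M_L)^m,\qquad s^{-m}\min(1,s)^n\le\Theta(s).$$
Using the second inequality with $s=M_L/\la\tau\ra$, we find
\begin{equation}\label{hi}
\la\tau\ra^{n/2}|S_K(\tau;\sigma^\vt_{hy},\sigma^{\vt'}_{hx})|\les\|V\|_{[\beta]}\min\big(\vt^mh^\alpha\Theta_h,\ h^{-1}(\vt^2\la\tau\ra)^m\big).
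\end{equation}

Let $U_h[V]$ be the right side of \eqref{stone} with $f=\dd_y$ and $g=\dd_x$. It is holomorphic in $V\in\mathcal B$. Put
$$\cS[V]=h^{-n}\la\tau\ra^{n/2}\big(U_h[V]-U_h[0]\big),$$
so that $|U_h[V]-U_h[0]|\le|t|^{-n/2}|\cS[V]|$. By Lemma~\ref{lem:K}(2), the sources differ from point sources by $O(h^{-2}\|V\|_{[\beta]})$. Thus \eqref{hi} with $\vt=1$, together with \eqref{Fbound}, gives
\begin{equation}\label{rough}
|\cS[V]|\les\|V\|_{[\beta]}\min\big(h^\alpha\Theta_h,\ h^{-1}\la\tau\ra^m\big).
\end{equation}
Also $\sum_h|U_h[0]|\les|t|^{-n/2}$, by \eqref{Fbound} and the argument for \eqref{Thsum}.

\begin{proof}[Proof of Theorem~\ref{thm:high}]
In part (1), $\la H\ra^{-\alpha/2}$ multiplies the $h$-th piece by $h^{-\alpha}$, up to a harmless change of $\zeta$. So \eqref{rough} and \eqref{Thsum} suffice.

For part (2) it is enough to prove
\begin{equation}\label{goal}
|\cS[V]|\les\Theta_h+h^{-1/2}.
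\end{equation}
If $|\tau|\le h^{1/(2m)}$, this is contained in \eqref{rough}. Assume from now on that $|\tau|\ge h^{1/(2m)}$.

For dyadic $\mu\ge1$ let $V_\mu=\Phi(D/\mu)V$, and let $V_{1/2}=0$. The kernel of $\Phi(D)$ has vanishing moments of all positive orders. Taylor's formula therefore gives
\begin{equation}\label{LP}
\|V-V_\mu\|_{[\beta]}\les\mu^{-\alpha}.
\end{equation}
This is the only use of the smoothness of $V$. Let $k_0=2n+2$, and let $\mu_*$ be the largest dyadic number with $16k_0\mu_*/h\le\frac1{32}$. By Cauchy's inequalities and \eqref{rough}, $\cS$ has Lipschitz constant $O(h^\alpha\Theta_h)$ on bounded sets of potentials. Hence
\begin{equation}\label{top}
|\cS[V]-\cS[V_{\mu_*}]|\les\Theta_h .
\end{equation}

Now fix $\mu\le\mu_*$, and choose the distinguished direction so that $(x-y)_\perp=0$. Put
$$\vt=\max\big(16k_0\mu/h,\ |\tau|^{-\frac12+\eta}\big),\qquad\eta=\frac1{12m}.$$
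Then $h^{-1}\le\vt\le\frac1{32}$. For $W\in\mathcal B$ let $W_{(h)}(z)=h^{-2}W(z/h)$. As a multiplication operator it has size $(h^{-2}\|W\|_{[\beta]},h)$. Define the holomorphic function
$$\cS^\vt[W]=-\la\tau\ra^{n/2}S_{W_{(h)}}(\tau;\sigma^\vt_{hy},\sigma^{4\vt}_{hx}).$$
We claim that
\begin{equation}\label{cone}
|\cS[W]-\cS^\vt[W]|\les h^{-2}\qquad\text{for }W=V_\mu\text{ and }W=V_{\mu/2}.
\end{equation}

Assume this for the moment. If $\vt=16k_0\mu/h$, then \eqref{hi}, Cauchy's inequalities and \eqref{LP} give
$$|\cS^\vt[V_\mu]-\cS^\vt[V_{\mu/2}]|\les\mu^{-\alpha}(\mu/h)^mh^\alpha\Theta_h=(\mu/h)\Theta_h .$$
Otherwise $|\tau|^{1/2-\eta}\le h$, so $|\tau|\le h^3$. The second bound in \eqref{hi} then shows that the same difference is
$$\les\mu^{-\alpha}h^{-1}|\tau|^{2\eta m}\le\mu^{-\alpha}h^{-1/2}.$$
Sum over the $O(\log h)$ values of $\mu\le\mu_*$, and use \eqref{top} and \eqref{cone}. This gives \eqref{goal}.

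It remains to prove \eqref{cone}. Expand $\cS[\upsilon W]$ and $\cS^\vt[\upsilon W]$ in powers of $\upsilon\in\mathbb C$. Both are $O(h^{\alpha+1/4})$ on a disc of radius $\approx h^{1/4}$. At $\upsilon=1$, the terms of degree greater than $k_0$ therefore contribute $O(h^{\alpha-k_0/4})=O(h^{-2})$.

For $1\le k\le k_0$, the $k$-th coefficients are $\la\tau\ra^{n/2}$ times $Z_k(hx,hy)$ and $\la Z_k\sigma^\vt_{hy},\sigma_{hx}^{4\vt}\ra$, respectively, where
$$Z_k=\frac{(-1)^k}{\pi i}\sum_\pm\pm\int e^{i\tau\lambda^2}\lambda\zeta(\lambda)R_0^\pm(W_{(h)}R_0^\pm)^k\,d\lambda .$$
Each factor $W_{(h)}$ shifts momenta by at most $4\mu/h$, so the total shift is at most $\vt/4$. If the incoming momentum has $|\xi|\ge3$, all later momenta exceed $2$ and the two signs cancel. By symmetry, $Z_k=\Phi(D)Z_k\Phi(D)$. The bound on the total shift also shows that
$$p(D_\perp/4\vt)Z_kp(D_\perp/\vt)=Z_kp(D_\perp/\vt).$$
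So the difference of the two coefficients is $\la\tau\ra^{n/2}$ times the kernel of
\begin{equation}\label{Zerr}
Z_k\,\Phi(D)\big(1-p(D_\perp/\vt)\big)
\end{equation}
at $(hx,hy)$.

Write $\zeta(\sqrt{E})=\int\varphi(s)e^{isE}ds$, with $\varphi$ a Schwartz function. Let $H_\upsilon=-\Delta+\upsilon W_{(h)}$ for real $\upsilon$. Then $Z_k$ is the $k$-th Taylor coefficient of
$$e^{i\tau H_\upsilon}\zeta(\sqrt{H_\upsilon})=\int\varphi(s-\tau)e^{isH_\upsilon}\,ds .$$
We may differentiate under the integral, since $\|\partial_\upsilon^ke^{isH_\upsilon}\|\le(|s|\|W_{(h)}\|_\infty)^k$. Duhamel's formula gives
$$Z_k=i^k\int\varphi(s-\tau)\int_{s_0+\dots+s_k=s}e^{-is_k\Delta}W_{(h)}\cdots W_{(h)}e^{-is_0\Delta}\,d\vec s\,ds,$$
where all $s_j$ have the sign of $s$.

Expand each $W_{(h)}$ in Fourier modes. Since $\beta>\frac n2$ and $\widehat W$ is supported in $B_{4\mu}$, we have $\|\widehat{W_{(h)}}\|_1\les h^{n/2}$. Let $\xi+\xi_j$ be the successive momenta, so that $\xi_0=0$ and $|\xi_j|\le\vt/4$. Put $\bar\xi=s^{-1}\sum s_j\xi_j$. This is a convex combination, so $|\bar\xi|\le\vt/4$. Up to a unimodular factor, the $\xi$-integral in the kernel of \eqref{Zerr} is
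$$\int e^{i(s|\xi+\bar\xi|^2+h\xi\cdot(x-y))}\,\Phi(\xi)\big(1-p(\xi_\perp/\vt)\big)\,d\xi .$$
Since $(x-y)_\perp=0$, the gradient of the phase in $\xi_\perp$ is $2s(\xi_\perp+\bar\xi_\perp)$. On the support $|\xi_\perp|\ge\vt$, so this gradient has length at least $|s||\xi_\perp|$. Integration by parts bounds the integral by $C_N\la\vt^2s\ra^{-N}$.

Since $\vt^2|\tau|\ge|\tau|^{2\eta}$, the difference of the coefficients is
$$\les h^{nk_0/2}\,|\tau|^{\frac n2+k_0-2\eta N}.$$
For large $N$ this is $O(h^{-2})$, because $|\tau|\ge h^{1/(2m)}$. This proves \eqref{cone}.
\end{proof}

\begin{rmk}\label{rmk:four}
The proof of \eqref{graded} applies to any $\chi\in C_c^\infty(\R)$. The restriction $n\ge5$ is needed only to treat the eigenfunctions. If $n=4$ and $1+VG_0$ is invertible on $L^1$, the proof goes through with $P_e=0$. So for $n\ge4$, $\beta>\frac{n+1}2$ and zero a regular point,
$$\|e^{itH}\la H\ra^{-\frac{n-3}4}P_{ac}\|_{L^1\to L^\infty}\les|t|^{-n/2}.$$
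This is the first of the two estimates conjectured in \cite[Remark 3]{MV}. If in addition $\la x\ra^\beta V\in C^{(n-3)/2}$, then \eqref{disp} holds.
\end{rmk}

\section{Sharpness of the decay rates}\label{sec:sharp}

As in \cite{GV}, we match the sign of the potential to the phase of the first Born term. Here this is done at a fixed energy and far from the origin.

Let $2<\beta\le\frac{n+1}2$, so that $t^{-n/2}=o(\gamma_\beta(t))$. By scaling we may assume that $\chi=1$ on $[0,4]$. Take $h=1$ and $\zeta=\zeta_1^2$, where $\zeta_1\in C_c^\infty(\frac12,2)$ equals one near $1$. Enlarge $\Phi$ as in Lemma~\ref{lem:K}(3). The potentials constructed below obey a fixed bound on $\|V\|_{[\beta]}$, so one choice of $\Lambda$ serves for all of them. With $u_y^\pm=\Phi(D)^2R_0^\pm(\lambda^2)\dd_y$, put
$$Q_{t,x,y}(z)=\frac1{\pi i}\sum_\pm\pm\int e^{it\lambda^2}\lambda\zeta(\lambda)u_x^\pm(z)u_y^\pm(z)\,d\lambda .$$

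\begin{lemma}\label{lem:firstborn}
As $t$, $|x|$ and $|y|$ tend to infinity,
$$U_1(t)(x,y)=-\int Q_{t,x,y}V\,dz+o(\gamma_\beta(t)).$$
\end{lemma}

\begin{proof}
The term $F$ is $O(t^{-n/2})$. We have $A^{-1}\dd_y-\dd_y=-A^{-1}VG\dd_y\to0$ in $L^1$, with derivatives. By \eqref{Sgamma} we may therefore use point sources in $S_K$.

Each fixed term of \eqref{tele} contributes $O(t^{-n/2})$, and this remains true if $u_{L/2},v_L$ are replaced by $u,v$. By \eqref{shell},
$$\frac{N_L(u_L-u)+N_L(u_{L/2}-u)}{L^{1/2}\varpi^1_L(y)}\les\sum_{L'\le L}(L')^{\frac74-\beta}\min\Big(1,\frac{L'}L+\frac{L'}{|y|}\Big)^m .$$
The right side tends to zero as $L,|y|\to\infty$, and the same holds for $v$. So the sum \eqref{tele} may be replaced by $\la Ku,v\ra$ at a cost of $o(\gamma_\beta(t))$.

Finally, $K-\Phi(D)V\Phi(D)=-\Phi(D)VGA^{-1}V\Phi(D)$ has size $(C,1)$ with $2\beta$ in place of $\beta$. By Step 3 of the proof of Proposition~\ref{prop:born}, it contributes $O(\gamma_{2\beta}(t))=o(\gamma_\beta(t))$.
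\end{proof}

Write $x=(x_\perp,x_n)$, and call a function \emph{axial} if it is invariant under the action of $O(n-1)$ on $x_\perp$. Let $Q_t=Q_{t,x,y}$ with $x=(0,t^{1/4})$ and $y=(0,2t)$. This function is axial.

\begin{lemma}\label{lem:V1}
There are times $t_j\to\infty$ and a real axial $V_1$, with all derivatives $O(\la x\ra^{-\beta})$, such that $|\int Q_{t_j}V_1|\gtrsim\gamma_\beta(t_j)$. For bounded $q$ of compact support, $\int Q_{t_j}q=o(\gamma_\beta(t_j))$.
\end{lemma}

\begin{proof}
By \eqref{osc}, $|Q_t(z)|\les t^{-1/2}\la z-x\ra^{-m}\la z-y\ra^{-m}$. So $Q_t=O(t^{-n/2})$ on bounded sets, which gives the last assertion. Also $Q_t\la z\ra^{-\beta}$ is integrable.

Let $\Omega_t=\{t^{1/2}<|z|<ct\}$ with $c$ small. For $z\in\Omega_t$, the term with the minus sign has a nondegenerate stationary point at
$$\lambda=\frac{|z-x|+|z-y|}{2t}=1+O(c).$$
The other term has no stationary point. The Hankel asymptotics and stationary phase give $|Q_t(z)|\approx t^{-n/2}|z|^{-m}$ on $\Omega_t$ for large $t$. Hence
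$$\int_{\Omega_t}|Q_t|\la z\ra^{-\beta}dz\approx t^{-n/2}\int_{t^{1/2}}^{ct}r^{m-\beta}dr\approx\gamma_\beta(t).$$

Let $W_t$ be $\la z\ra^{-\beta}\one_{\Omega_t}$ times the sign of either $\operatorname{Re}Q_t$ or $\operatorname{Im}Q_t$, chosen so that $|\int Q_tW_t|\gtrsim\gamma_\beta(t)$. If $t_j$ grows fast enough, the sets $\Omega_{t_j}$ are disjoint and $\sum_{i\ne j}|\int Q_{t_j}W_{t_i}|=o(\gamma_\beta(t_j))$. For $i<j$ this uses the bound on bounded sets, and for $i>j$ the integrability of $Q_{t_j}\la z\ra^{-\beta}$.

All the $Q_t$ have Fourier support in one fixed ball. We may therefore take for $V_1$ the convolution of $\sum W_{t_j}$ with a real radial Schwartz function whose Fourier transform is one near that ball.
\end{proof}

\begin{lemma}\label{lem:tune}
For each $\kappa\in\{0,1,2\}$ and all small $\eta>0$ there is a real $q$, supported in $B_1$ and bounded uniformly in $\eta$, such that $V=q+\eta V_1$ has a zero eigenvalue of type $\kappa$.
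\end{lemma}

\begin{proof}
Let $\ell=2-\kappa$, let $k$ be the first positive zero of $J_{\ell+(n-4)/2}$, and put $V_0=-k^2\one_{B_1}$. Matching at $|x|=1$ shows that $V_0$ has a zero energy eigenfunction of angular momentum $j$ exactly when $J_{j+(n-4)/2}(k)=0$. The first zero of $J_\nu$ increases with $\nu$. By the recurrence relations, $J_\nu$ has no positive zero in common with $J_{\nu+1}$ or $J_{\nu+2}$. So only $j=\ell$ occurs. The eigenfunctions are $\phi(|x|)Y(x)$, with $Y$ a homogeneous harmonic polynomial of degree $\ell$ and $\phi(r)=r^{2-n-2\ell}$ for $r>1$. By Lemma~\ref{lem:eig}, if $\ell\le1$ their moment of order $\ell$ is nonzero.

The operator $B(V)=|D|^{-1}V|D|^{-1}$ is compact and self-adjoint on $L^2$. Hardy's inequality gives $\|B(V)\|\les\|V\|_{[\beta]}$, and Lemma~\ref{lem:eig} gives $\ker(1+B(V))=|D|\cN$. Under $O(n-1)$, the harmonic polynomials of degree $\ell$ split into irreducible pieces of angular momentum $j=0,\dots,\ell$ in $x_\perp$, each occurring once. So for axial $V$ near $V_0$, the spectrum of $B(V)$ near $-1$ consists of smooth branches $\mu_0(V),\dots,\mu_\ell(V)$, one for each piece.

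At $V_0$, the derivative of $\mu_j$ in an axial direction $q'$ is $\int q'\rho_j$. Here $\rho_j$ is the $O(n-1)$-average of the square of a normalized eigenfunction in the $j$-th piece. At points of the axis near, but not at, the origin, $\rho_j$ vanishes to order exactly $2j$. So the $\rho_j$ are linearly independent on $B_1$. By the implicit function theorem there is $q'=O(\eta)$ in the span of the $\rho_j\one_{B_1}$ such that $V=V_0+q'+\eta V_1$ satisfies
$$\mu_\ell(V)=-1,\qquad\mu_j(V)=-1+\eta\quad(j<\ell).$$

Then $\cN\neq\{0\}$ consists of functions of angular momentum $\ell$ in $x_\perp$. Thus all moments of $V\psi$ of order less than $\ell$ vanish. As $\eta\to0$, suitably normalized eigenfunctions converge in $\dot H^1$ to those of $V_0$, and by Lemma~\ref{lem:eig} they are uniformly $O(\la x\ra^{2-n-\ell})$. By dominated convergence, if $\ell\le1$ the moment of order $\ell$ is nonzero for small $\eta$.
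\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $V$ from Lemma~\ref{lem:tune}. For the example with $\cN=\{0\}$, take $V=\eta V_1$ with $\|B(V)\|<1$. Lemmas~\ref{lem:firstborn} and \ref{lem:V1} give
$$\|U_1(t_j)\|_{L^1\to L^\infty}\gtrsim\gamma_\beta(t_j)$$
for large $j$. We have $U_1(t)=\zeta_1(\sqrt H)U(t)\zeta_1(\sqrt H)$. For bounded $V$, any $C_c^\infty$ function of $H$ is bounded on $L^1$ \cite{JN}. Since $P_e\zeta_1(\sqrt H)=0$, the required $f_j,g_j$ can be found in the range of $\zeta_1(\sqrt H)$.
\end{proof}

\section{Spectral characterization and integral estimates}\label{sec:int}

Every $\psi\in\cN$ satisfies $\psi=-G_0V\psi$. Conversely, we have the following.

\begin{lemma}\label{lem:eig}
Let $\psi\in L^p$, $2\le p\le\infty$, satisfy $\psi=-G_0V\psi$. Then $|\psi|\les\la x\ra^{2-n}\|\psi\|_p$, and so $\psi\in\cN$. If $\int V\psi=0$, the exponent improves to $1-n$. If also $\int xV\psi=0$, it improves to $-n$. The constants depend only on $n$, $p$, $\beta$ and $\|V\|_{[\beta]}$.
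\end{lemma}

\begin{proof}
Split the kernel of $G_0$ at $|z|=1$. The far part of $G_0V$ maps $L^p$ to $L^\infty$. The near part lowers $1/p$ by any amount less than $2/n$. Iterating, we find that $\psi\in L^\infty$.

Let $|g|\les\la x\ra^{-s}$ with $s>2$ not an integer. Let $\ell\in\{0,1,2\}$, and suppose that the moments of $g$ of order less than $\min(\ell,s-n)$ vanish. Taylor expansion of $|x-y|^{2-n}$ in the region $|y|<|x|/2$, and direct estimates elsewhere, give
$$|G_0g|\les\la x\ra^{2-\min(s,n+\ell)}.$$
Apply this repeatedly to $g=V\psi$. Each step gains almost $\beta-2$ powers of decay, until the exponent $2-n-\ell$ is reached. Carrying this out for $\ell=0,1,2$ in turn also shows that each moment converges before it is used.
\end{proof}

In particular $\cN$ is finite dimensional, being the kernel of $1+G_0V$ on $L^\infty$, and $P_e$ is bounded from $L^1$ to $L^2\cap L^\infty$.

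\begin{proof}[Proof of Lemma~\ref{lem:W}]
Extend $\phi$ to $\R$ by an operator that is bounded on $H^k$ for all $k\le n+1$. Then \eqref{embed} follows from Cauchy--Schwarz and Plancherel, since $\int(1+|\rho|/M)^{-2}d\rho=2M$.

For \eqref{osc}, take $\phi=e^{i\lambda\rho}$. The integral is $O(\la\tau\ra^{-1/2})$ by van der Corput's lemma. It is $O(\la\tau\ra^{-n-1})$ if $|\rho|\le|\tau|/2$, by integration by parts. In all cases it is
$$\les\la\tau\ra^{-1/2}\min\Big(1,\frac{M+|\rho|}{\la\tau\ra}\Big)^n\le\la\tau\ra^{-1/2}\min\Big(1,\frac M{\la\tau\ra}\Big)^n\Big(1+\frac{|\rho|}M\Big)^n .$$
Now integrate in $\rho$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
We take the plus sign. The kernel of $(1-\Phi(D))R_0$ is $O(|z|^{2-n}\la z\ra^{-N})$ with derivatives, and that of $\Phi(D)R_0$ is smooth. So for $\vt=1$, \eqref{R1} shows that
$$|e^{-i\lambda|z-y|}u(z)|\les\la z-y\ra^{-m}\quad\text{with derivatives.}$$
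Both bounds follow, since $\|\la z-y\ra^{-m}\|_{L^2(B_r)}\les r^{1/2}\varpi_r^1(y)$ and $||z-y|-|y||\le r$ on $B_r$.

Now let $\vt\le\frac18$. Then $\sigma_y^\vt=\int\sigma^1_{y+w}\,d\pi(w)$, where $\pi$ is the measure on the hyperplane $w_\parallel=0$ with density $\vt^{n-1}\check p(\vt w_\perp)$. Since $r\ge1/\vt$, we have $\int\la w/r\ra^Nd|\pi|\les1$. Moving $y$ to $y+w$ costs only powers of $\la w/r\ra$ in the bounds just proved. Therefore
$$N_r(u)\les r^{1/2}\varpi_r^1(y),\qquad\|\partial_\lambda^k(e^{-i\lambda|y|}u)\|_{L^2(B_r)}\les r^{k+1/2}\varpi^1_r(y).$$
As $\varpi_r^1\le r^m\varpi_r^\vt$, the second assertion follows. It remains to show that $N_r(u)\les r^{1/2}\vt^m$.

For $z\in B_r$ put $X=\vt(z-y)_\perp$, $Z=|(z-y)_\parallel|$ and $T=\vt^2Z$. We claim that
\begin{equation}\label{beam}
\|u(\cdot,z)\|_{W(r+|y|)}\les\vt^{n-1}\la T\ra^{-m}\big\la X/\la T\ra\big\ra^{-n}.
\end{equation}
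The square of the right side has integral $O(\vt^{2m})$ in $z_\perp$. Since $z_\parallel$ ranges over an interval of length $2r$, the claim suffices.

The part of $u$ coming from $(1-\Phi(D))R_0$ is $O(\vt^{n-1}\la X\ra^{-N}\la Z\ra^{-N})$ with derivatives, because $|w_\perp|^{2-n}$ is locally integrable on $\R^{n-1}$. For the other part, use the one dimensional resolvent in the distinguished direction and substitute $\xi_\perp=\lambda\vt\eta$. This gives
$$R_0p(D_\perp/\vt)\dd_y(z)=c\,\vt^{n-1}\lambda^{n-2}e^{i\lambda Z}\int_{\R^{n-1}}e^{i\lambda(X\cdot\eta-T\Psi(\eta))}\frac{p(\lambda\eta)\,d\eta}{\sqrt{1-\vt^2|\eta|^2}},$$
where $\Psi(\eta)=\vt^{-2}(1-\sqrt{1-\vt^2|\eta|^2})$. The function $\Psi$ is smooth and strictly convex on $|\eta|\le5$, uniformly in $\vt$, and the integrand is supported in $|\eta|\le4$.

If $|X|\gg\la T\ra$, integration by parts shows that the integral is $O(\la X\ra^{-N})$ with derivatives. If $|X|+T\les1$, it is $O(1)$ with derivatives. In the remaining case $T\gtrsim1$ and $|X|\les T$. Stationary phase then writes the integral as $e^{i\lambda\rho}$, with $|\rho|\les T$, times a function that is $O(T^{-m})$ with derivatives. Since $Z+T\les r+|y|$, the oscillating factors have bounded $W(r+|y|)$ norm. This proves \eqref{beam}.
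\end{proof}

\end{document}
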